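\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\curl}{\nabla\times}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}

\begin{center}
{\large\bf KNOTTED FLOWLINES ON THE ROUND THREE-SPHERE\\ AND IN THE ABC FLOW}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct steady nonsingular Euler flows on the round $S^3$ whose closed
flowlines realize every knot and link type. They are polynomial eigenfields of
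curl, orthogonal to tight contact structures, and they exist precisely for the
even eigenvalues $\lambda$ with $|\lambda|\geq4$. When $|\lambda|\geq312$ they
realize every transverse link type. We also show that certain nonsingular ABC
fields on Euclidean $\R^3$ contain all knots and links.

\medskip\noindent
{\sc AMS classification: 57K10, 57K33, 35Q31, 37C27.}
\end{abstract}

\section{Introduction}

A closed particle path in a steady three-dimensional flow is a knot, and the
list of knots and links that occur is one measure of the complexity of the
flow. Etnyre and Ghrist proved that the Euler equations do not restrict this
list, provided that the metric may be chosen along with the flow.

\medskip\noindent
{\bf Theorem (\cite{EG00})} {\em For some Riemannian metric on $S^3$ there is a
nonsingular real-analytic steady Euler flow, transverse to a tight contact
structure, whose closed flowlines realize every knot and link type.}

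\medskip
They asked whether such flows exist on the round sphere or on Euclidean space.
We show that all of their conclusions hold for the round metric, and we
determine the eigenvalues of curl at which this happens.

\medskip\noindent
{\bf Main Theorem} {\em Let $\lambda\neq0$. The round unit sphere $S^3$ carries
a nonsingular solution of $\curl u=\lambda u$ whose closed flowlines realize
every knot and link type if and only if $\lambda$ is an even integer and
$|\lambda|\geq4$. For each such $\lambda$, the eigenspace contains a nonempty
open set of these fields, each orthogonal to a tight contact structure. If
$|\lambda|\geq312$, each field in this set realizes every transverse link type
of its contact structure.}

\medskip
The fields are explicit. For $\lambda=4$, on $S^3\subset\C^2$, one may take
\[
u=\eta\,(|z_1|^2-|z_2|^2)\,(iz_1,iz_2)
 +(\bar z_2^2-c^2\bar z_1^2+i\eta z_1z_2)\,(-\bar z_2,\bar z_1),
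 \qquad \eta=c\eps/4,
\]
choosing first $\eps>0$ and then $c>0$ small. In Euclidean space the classical
Arnold--Beltrami--Childress family already contains examples.

\medskip\noindent
{\bf Theorem} {\em For all small $\eps>0$, the ABC field on Euclidean $\R^3$
with $(A,B,C)=(1,1-\eps,\eps)$ is nonsingular, is orthogonal to a tight contact
structure, and has closed flowlines of every knot and link type.}

\medskip
On the round sphere each eigenspace is finite-dimensional, so cutting and
pasting is not available. We begin instead with an eigenfield that vanishes
along circles, and perturb it so that the circles become slow hyperbolic
orbits. The fast jumps between two of them produce a horseshoe whose embedding
can be computed, and Ghrist's theorem \cite{Ghr97} then supplies all links. The
transverse statement needs a further ingredient: every transverse link is the
closure of a braid made from one full twist and a {\em bounded} number of
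riffle shuffles (Proposition~\ref{prop_Riffles}).

The closest earlier work on the round sphere is that of Enciso, Peralta-Salas
and Torres de Lizaur \cite{EPT17}. They realize any one finite link in an
eigenfield whose eigenvalue is odd and sufficiently large in terms of the link.
Such fields have zeros. Indeed, Peralta-Salas and Slobodeanu \cite{PS20} showed
that nonsingular eigenfields have even eigenvalue, and they gave overtwisted
examples for each even $|\lambda|\geq4$. The Euclidean half of the question was
answered by Enciso and Peralta-Salas \cite{EP12}, who realize any locally
finite link in a Beltrami field, without control of its zeros or its growth.
Random Beltrami fields on $\R^3$ also contain all knots, along with infinitely
many zeros \cite{EPR23}. Our Euclidean examples are nonsingular, tight and
spatially periodic. They lie in a near-integrable regime close to the one
studied in \cite{MXYZ16}.

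As far as we know, the transverse statement is new even for Reeb flows with no
condition on the metric. It is sometimes attributed to \cite{EG00}, but that
paper realizes topological types, and its authors doubt that their flows
contain all transverse types. Hryniewicz, Salom\~ao and Siefring \cite{HSS25}
show that no dynamically convex Reeb flow on $S^3$ contains them all. We do not
claim that the threshold $312$ is sharp.

\section{Background}

This section fixes conventions and states the known results that we use.

\subsection{Beltrami fields}

Let $u$ be a vector field with dual 1-form $\alpha$. The equation
$\curl u=\lambda u$ reads $d\alpha=\lambda*\alpha$. For constant $\lambda\neq0$
it implies that $u$ is divergence-free and solves the steady Euler equations
with pressure $-|u|^2/2$. If $u$ is nonsingular, then $\xi=\ker\alpha=u^\perp$
is a contact structure and $u/|u|^2$ is the Reeb field of $\alpha$.

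Orient $S^3$ as the boundary of the unit ball in $\C^2$, and let $E_\lambda$ be
the space of solutions on $S^3$. A reflection exchanges $E_\lambda$ and
$E_{-\lambda}$, so we assume from now on that $\lambda>0$. Every vector field
on $S^3$ and its dual form can be written as
\begin{equation}\label{eq_Frame}
\begin{aligned}
u&=f\,(iz_1,iz_2)+\bar g\,(-\bar z_2,\bar z_1),\\
\alpha&=f\im(\bar z_1dz_1+\bar z_2dz_2)+\re\big(g\,(z_1dz_2-z_2dz_1)\big),
\end{aligned}
\end{equation}
with $f$ real, $g$ complex and $|u|^2=f^2+|g|^2$. The following description of
$E_\lambda$ is classical.

\begin{lemma}\label{lem_Eigen}
The field $u$ lies in $E_\lambda$ if and only if $f$ and $g$ are restrictions
of homogeneous polynomials on $\R^4$ of degree $\lambda-2$ that satisfy
\begin{equation}\label{eq_Closed}
g_{\bar z_1}=if_{z_2},\qquad g_{\bar z_2}=-if_{z_1}.
\end{equation}
\end{lemma}
\pf Extend $f$ and $g$ homogeneously with degree $\lambda-2$, and let
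$\omega_0$ be the standard symplectic form. The 2-form
\begin{equation}\label{eq_Omega}
\omega=f\omega_0+\re(g\,dz_1\wedge dz_2)
\end{equation}
is self-dual, and its contraction with the radial field is $\alpha$ along
$S^3$. Thus $\omega=r^{\lambda-1}dr\wedge\alpha+r^\lambda*\alpha$, which is
closed exactly when $d\alpha=\lambda*\alpha$. The $(2,1)$-part of $d\omega=0$
is (\ref{eq_Closed}). These equations force $f$ and $g$ to be harmonic, and a
harmonic function on $\R^4-\{0\}$ that is homogeneous of degree greater than
$-2$ is a polynomial. \qed

\begin{cor}[cf.\ \cite{PS20}]\label{cor_Necessary}
If a nonsingular field in $E_\lambda$ has a knotted closed flowline, then
$\lambda$ is an even integer and $\lambda\geq4$.
\end{cor}
\pf By the lemma, $\lambda$ is an integer and $\lambda\geq2$. If $\lambda$ is
odd, then $(f,g):S^3\to\R^3$ is an odd map, and it has a zero by the
Borsuk--Ulam theorem. If $\lambda=2$, then $f$ and $g$ are constant and the
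flowlines are great circles. \qed

\subsection{Contact topology}

A braid is a motion of points in $\C$ that begin and end on the real axis.
Counterclockwise crossings are positive, and products are read in time order.
We write $\Delta$ for the positive half twist, and $\beta\oplus\gamma$ for
$\beta$ placed to the left of $\gamma$. The mirror image of a braid is obtained
by changing all of its crossings.

Let $K$ be a transverse knot. Draw a closed braid $\beta$ in a tubular
neighborhood of $K$, using the Seifert framing, and contract it towards $K$. It
becomes a transverse link. By compactness, the same is true uniformly along any
braid isotopy of $\beta$ and any transverse isotopy of $K$. So the transverse
type of this satellite is well defined. When $K$ is a Hopf fibre in the
standard structure $\xi_0$ on $S^3$, the satellite is the usual transverse
closure $\widehat\beta$.

\begin{thm}\label{thm_Contact}
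\begin{enumerate}
\item[(a)] {\rm\cite{Gro85,Eli90,Eli92}} Let $\xi$ be a positive contact
structure on $S^3$. If a symplectic form on the closed 4-ball induces the
standard orientation and is positive on $\xi$, then $\xi$ is tight, and hence
contactomorphic to $\xi_0$.
\item[(b)] {\rm\cite{Eli93}} A transverse unknot in $(S^3,\xi_0)$ with
self-linking number $-1$ is transversely isotopic to a Hopf fibre.
\item[(c)] {\rm\cite{Ben83}} Every transverse link in $(S^3,\xi_0)$ is
transversely isotopic to some $\widehat\beta$. The self-linking number of
$\widehat\beta$ is the exponent sum of $\beta$ minus the number of strands.
\end{enumerate}
\end{thm}

\subsection{Template theory}\label{sec_Template}

We need only braided templates, and we describe them through the braids they
carry. See \cite{GHS97} for the general theory. In a {\em positive permutation
braid} all crossings are positive and no two strands cross twice. Such a braid
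is determined by its permutation.

\begin{dfn}{\em
Cut the strands into a left and a right interval, either of which may be empty.
A positive permutation braid is a {\em positive riffle} if its permutation
increases on both intervals. It is a {\em positive fold} if its permutation
increases on the left interval and decreases on the right one. {\em Negative}
riffles and folds are the mirror images of these. The cut is part of the data.
}\end{dfn}

Follow a strand forever around a closed product of riffles or folds, and record
$0$ or $1$ at each factor according as it enters the left or the right
interval. This sequence is the {\em itinerary} of the strand.

Consider a planar flow that is $2\pi$-periodic in its time variable $\tau$.
Suppose that its period map takes two disjoint vertical strips $V_0,V_1$ of a
rectangle onto horizontal strips and satisfies the usual cone conditions
\cite{Mos73}. There is then a hyperbolic suspended 2-shift. By the Template
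Theorem \cite{BW83b}, collapsing the stable direction carries its periodic
orbits bijectively to those of a template with one branchline and two strips,
by an isotopy on each finite set of orbits. The collapse preserves $\tau$, so
this is a braid isotopy.

The two strips of the template form a framed braid on two strands. The space of
pairs of distinct framed points in $\C$ is homotopy equivalent to a 3-torus, so
the template is determined up to $\tau$-preserving isotopy by three angles
$(\vartheta_0,\vartheta_1,\vartheta)$. Here $\vartheta_j\in\pi\Z$ is the angle
through which a horizontal tangent vector in $V_j$ turns during one period. The
angle $\vartheta\in\frac\pi2+\pi\Z$ is that through which the vector joining
two orbits turns, where the orbits lie one in each strip, start on a common
horizontal, and end on a common vertical.

The triple $(0,m\pi,\frac\pi2)$ gives the braided form of the Lorenz-like
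template ${\cal L}(0,m)$ \cite{BW83a,GHS97}. We call the template with angles
$(0,-\pi,-\frac\pi2)$ the {\em clockwise horseshoe}. One passage through it is
a negative fold.

\begin{lemma}\label{lem_Realize}
A closed product of $k$ negative folds whose strands have distinct itineraries
is realized by periodic orbits in the $k$-fold cover $\tau\in\R/2\pi k\Z$ of
the clockwise horseshoe.
\end{lemma}
\pf Take the orbits with the given itineraries. In the braid and on the
template, two strands are ordered by the same rule: compare their first
differing symbols, and reverse the result if an odd number of $1$'s came
before. So the two braids have the same permutation at each of the $k$ stages.
\qed

\begin{thm}[Ghrist \cite{Ghr97}]\label{thm_Ghrist}
The template ${\cal L}(0,-1)$ contains every link. That is, every link is the
closure of a braid $(\Delta^{-1}\oplus1)\rho$ whose strands have distinct
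itineraries, where $\rho$ is a positive riffle and $\Delta^{-1}$ acts on its
left interval.
\end{thm}

We locate orbits using Fenichel's theorem \cite{Fen79}, in the following form.
Let $X_\eps$ be a smooth family of vector fields on a 3-manifold. Suppose that
$X_0$ has a circle of zeros with one positive and one negative normal
eigenvalue. Then for small $\eps$ the field $X_\eps$ has a nearby invariant
circle with two-dimensional local stable and unstable manifolds. For any given
finite $r$, these are of class $C^r$ jointly with $\eps$.

\section{A round Beltrami field with all knots}\label{sec_Round}

We first record what three passages through a horseshoe can do. Part (a) of the
next lemma, together with Theorem~\ref{thm_Ghrist}, is a form of Kin's theorem
that the third power of the horseshoe induces all link types \cite{Kin00}.

\begin{lemma}\label{lem_Folds}
Let $\rho$ be a riffle with left interval $A$ and right interval $B$.
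\begin{enumerate}
\item[(a)] If $\rho$ is positive, then $\Delta^2(\Delta^{-1}\oplus1)\rho$, with
$\Delta^{-1}$ acting on $A$, is a product of three positive folds. In this
product $A$ reads $010$ and $B$ reads $101$.
\item[(b)] For either sign of $\rho$, the braid $\Delta^2\rho$ is a product of
three positive folds in which every strand reads $1$ exactly twice.
\end{enumerate}
\end{lemma}
\pf Regard $A$ and $B$ as ribbons, with positive half twists $T_A$ and $T_B$.
Let $\chi$ be the positive crossing that takes the order $AB$ to $BA$, and
$\chi'$ the positive crossing that takes it back. Twists slide along the
ribbons, and we have $\Delta=T_AT_B\chi$ and $\Delta^2=T_A^2T_B^2\chi\chi'$.

For (a), use the folds $T_B\chi$, $T_A\chi'$, $T_B\rho$. For (b) with $\rho$
positive, use $T_B\chi$, $T_A\rho'$, $\Delta$, where
$\rho'=\Delta\rho\Delta^{-1}$ is a positive riffle with intervals $B,A$. For
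(b) with $\rho$ negative, use $T_B$, $\Delta$, $T_A\chi'\rho$. Here $\chi'\rho$
is a positive riffle with intervals $B,A$, since the same ribbon lies on top at
every crossing of $\chi'$ and of $\rho$. In both cases $\Delta$ is a fold with
empty left interval. \qed

\medskip
Our eigenfields will be modeled, in a thin solid torus, on the system
\begin{equation}\label{eq_Model}
\dot w=e^{-i\tau}(\bar w^2-1)+i\eps\kappa w,\qquad\dot\tau=\eps,\qquad w\in\C.
\end{equation}
Chaos in planar equations of this kind has been obtained by topological methods
\cite{Wil14}. We need hyperbolicity and the exact embedding, for which we use
Shilnikov's boundary value method \cite{Shi67}.

\begin{thm}\label{thm_Horseshoe}
Fix $\kappa\in\R$. For all small $\eps>0$, the system (\ref{eq_Model}) has a
hyperbolic suspended 2-shift in $\{|w|<2\}$ whose template is the clockwise
horseshoe.
\end{thm}
\pf The system has the symmetry $(w,\tau)\mapsto(-w,\tau+\pi)$. For $\eps=0$
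the circles $w=\pm1$ consist of zeros with normal eigenvalues $2$ and $-2$.
Apply Fenichel's theorem, and straighten the stable and unstable manifolds
within each plane $\tau=\mathrm{const}$. This gives real coordinates $(a,b)$
near $w=1$ and, by symmetry, near $w=-1$, with
\begin{equation}\label{eq_Boxes}
w-1=e^{-i\tau/2}(a+ib)+\cdots,\qquad w+1=ie^{-i\tau/2}(a+ib)+\cdots.
\end{equation}
The omitted terms are $O(a^2+b^2+\eps)$, and both coordinates change sign when
$\tau$ increases by $2\pi$. In the boxes $Q_\pm=\{|a|,|b|\leq\delta\}$ about
$w=\pm1$ we have
\[
\dot a=aF,\qquad\dot b=-bG,\qquad F,G=2+O(\delta+\eps),
\]
where $F$ and $G$ have bounded first and second derivatives. We fix $\delta$
small and then take $\eps$ small. The proof has four steps.

\medskip
{\bf Claim 1:} {\em Fix an initial value of $\tau$, a time $T>0$, and
$b_{\rm in},a_{\rm out}\in[-\delta,\delta]$. Exactly one solution stays in a
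given box for $0\leq t\leq T$ and has $b(0)=b_{\rm in}$ and $a(T)=a_{\rm out}$.
It satisfies $|a(t)|\leq\delta e^{t-T}$ and $|b(t)|\leq\delta e^{-t}$. The map
$(b_{\rm in},a_{\rm out})\mapsto(a(0),b(T))$ has $C^1$ norm $O(e^{-T/2})$.}

{\em Proof of Claim 1:} Such solutions are the fixed points of
\[
a(t)=e^{2(t-T)}a_{\rm out}-\int_t^Te^{2(t-s)}a\,(F-2)\,ds,\qquad
b(t)=e^{-2t}b_{\rm in}-\int_0^te^{2(s-t)}b\,(G-2)\,ds.
\]
The terms $a(F-2)$ and $b(G-2)$ vanish at the origin and have Lipschitz
constant $O(\delta+\eps)$. So this operator preserves the set of paths in the
box and contracts it, uniformly in $T$. The solution therefore exists and is
unique, and its derivative $(p,q)$ with respect to either boundary value is
uniformly bounded. The decay estimates follow from $F,G\geq1$. Finally,
$\dot p=(F+aF_a)p+aF_bq$ gives
\[
|p(0)|\leq e^{-T}|p(T)|+O(1)\int_0^Te^{-t}|a(t)|\,dt=O\big((1+T)e^{-T}\big),
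\]
and $q(T)$ is estimated in the same way. \qed$_1$

\medskip
{\bf Claim 2:} {\em There is a solution $h$ that jumps from the point
$(-\delta/2,0)$ of $Q_+$ to the point $(0,-\delta/2)$ of $Q_-$ in bounded time,
with $\tau$ and $\im w$ both $O(\eps)$. Let $\Gamma$ be the flow map over this
fixed time interval, written in the box coordinates. Then $\Gamma$ has bounded
$C^2$ norm, and
\begin{equation}\label{eq_Jump}
\partial_a\Gamma(-\delta/2,0)=(\eps\mu_1,-\mu_2),
\end{equation}
where $\mu_1$ and $\mu_2$ tend to positive limits as $\eps\to0$.}

{\em Proof of Claim 2:} For $\eps=\tau=0$, the real segment from $1$ to $-1$ is
an orbit. So for small $\tau$ and $\eps$, the branch $a<0$ of the unstable
manifold in $Q_+$ meets the surface $b=-\delta/2$ of $Q_-$ in a curve
$a=M(\tau,\eps)$, with $M(0,0)=0$.

When $\eps=0$ the function $I=\im\big(e^{i\tau}(w^3/3-w)\big)$ is conserved. It
equals $\mp\frac23\sin\tau$ at $w=\pm1$, and in $Q_-$ it equals
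$\frac23\sin\tau+ab\,(2+O(\delta))$. Hence
\[
\tfrac43\sin\tau=\delta\,(1+O(\delta))\,M(\tau,0),
\]
and $M_\tau(0,0)>0$. The implicit function theorem gives a zero of $M$ at some
$\tau=O(\eps)$, and with it the solution $h$.

At the end of the jump, in the coordinates $(a,b,\tau)$, the unstable manifold
is tangent to $(M_\tau,0,1)$ and to the vector field $(0,G\delta/2,\eps)$. Its
section by the plane $\tau=\mathrm{const}$ is therefore tangent to
$(\eps M_\tau,-G\delta/2)$, and $\partial_a\Gamma$ is a multiple of this vector.
For $\eps=0$, the map $\Gamma$ takes the initial direction of motion
$-\partial_a$ to the final direction of motion $+\partial_b$. So the multiple
has a positive limit. \qed$_2$

\medskip
By symmetry there is a second jump, from $Q_-$ to $Q_+$, at
$\tau=\pi+O(\eps)$. Let $Q$ be the section of $Q_+$ at $\tau=-\pi/2$, which is
also its section at $\tau=3\pi/2$.

\medskip
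{\bf Claim 3:} {\em The period map takes two disjoint vertical strips
$V_0,V_1$ of $Q$ onto horizontal strips and satisfies the cone conditions.
Orbits from $V_0$ make both jumps, and orbits from $V_1$ stay in $Q_+$.}

{\em Proof of Claim 3:} Prescribe $b_{\rm in}$ at $\tau=-\pi/2$ and
$a_{\rm out}$ at $\tau=3\pi/2$. Claim 1 gives one solution with these data that
stays in $Q_+$. We construct a second one that makes both jumps.

Write $(a^-,b^-)$ and $(a^+,b^+)$ for the coordinates at the start and end of a
jump. By Claim 2, $|\partial a^+/\partial a^-|$ is at least a constant times
$\eps$ on a neighborhood of radius comparable to $\eps$. So for
$|b^-|,|a^+|\leq\eps^3$ we can solve for $(a^-,b^+)$ in terms of $(b^-,a^+)$,
with derivatives $O(1/\eps)$.

The three passages before, between and after the jumps each last longer than
$1/\eps$. By Claim 1 they express the four numbers $b^-,a^+$ in terms of the
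four numbers $a^-,b^+$ and the prescribed data, with $C^1$ norm
$O(e^{-1/(2\eps)})$. Composing the two maps gives a contraction of
$[-\eps^3,\eps^3]^4$. Its fixed point is the required solution.

For both solutions, the initial value of $a$ and the final value of $b$ are
functions of $(b_{\rm in},a_{\rm out})\in[-\delta,\delta]^2$ whose $C^1$ norms
tend to zero with $\eps$. Thus the initial points fill a vertical strip, the
final points fill a horizontal strip, and the cone conditions hold. The strips
are disjoint, since the orbits from one leave $Q_+$ and those from the other do
not. \qed$_3$

\medskip
{\bf Claim 4:} {\em The angles of the template are $(0,-\pi,-\frac\pi2)$.}

{\em Proof of Claim 4:} It suffices to compute them up to a small error. Let
$w_j$ be the solution from $V_j$ with $b_{\rm in}=a_{\rm out}=0$. Then $w_1$ is
the orbit $a=b=0$. Along it, $\partial_a$ turns with the frame
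(\ref{eq_Boxes}), so $\vartheta_1=-\pi$.

Before the first jump, $w_0-w_1$ points along the negative $a$-axis and turns
by $-\pi/4$. From the start of the first jump to the end of the second, it
stays close in direction to the negative real axis. Afterwards it points along
the $b$-axis and turns by another $-\pi/4$. So $\vartheta=-\pi/2$.

Now transport the vector $-\partial_a$ along $w_0$, and call its components
$(p,q)$. It is tangent to $b=0$ until the first jump, and it stays nearly
parallel to the real axis during the jump. By the proof of Claim 3, $w_0$ is
exponentially close (in $1/\eps$) to $h$ during the jump, and hence for any
further time $O(\log(1/\eps))$. Over such a time we may compute along $h$.

By (\ref{eq_Jump}), the vector arrives in $Q_-$ in the direction
$(-\eps\mu_1,\mu_2)$. Along $h$ we have $a=0$, so $\dot p=Fp$. Thus $p$ stays
negative, and the vector enters the cone $|q|<-p$ within time
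$O(\log(1/\eps))$. This cone is invariant along every orbit in the box. Inside
it, the slope $\sigma=q/p$ obeys $\dot\sigma=-(4+O(\delta))\sigma+O(|b|)$, so
$\sigma$ is exponentially small at the end of the passage. Relative to the
frame, the vector has turned from $+\partial_b$ to $-\partial_a$ through the
half-plane $p<0$, that is, by $+\pi/2$.

The symmetry acts on $\C$ by a rotation, so the second jump also contributes
$+\pi/2$. The frames turn by $-\pi$ over the period. Hence $\vartheta_0=0$.
\qed$_4$

\medskip
Claims 3 and 4 prove the theorem. \qed

\medskip
We now find this horseshoe in each even eigenspace.

\begin{prop}\label{prop_Field}
For each even $\lambda\geq4$ there is a nonempty open set
$U_\lambda\subset E_\lambda$ with the following properties. Every
$u\in U_\lambda$ is nonsingular, and $u^\perp$ is tight. If
$\phi_1\cdots\phi_\lambda$ is a product of negative folds whose strands have
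distinct itineraries, then some union of closed flowlines of $u$ has the
transverse type of the closure of $\Delta^2\phi_1\cdots\phi_\lambda$.
\end{prop}
\pf Write $\lambda=2n+2$, and set
\[
f_0=\sum_{j=0}^n(-1)^j\binom nj^2|z_1|^{2n-2j}|z_2|^{2j},\qquad
g_0=\frac i{n+1}\big(\bar z_1\partial_{z_2}f_0-\bar z_2\partial_{z_1}f_0\big).
\]
The polynomial $f_0$ is harmonic and has degree $n$ in $\bar z$. By Euler's
identity, $(f_0,g_0)$ satisfies (\ref{eq_Closed}). So does $(0,P)$ for any
holomorphic $P$. On the Hopf fibre $K=\{z_2=0\}$ we have $f_0=1$. Fix $R$ so
large that $f_0>0$ on the fibre $\{z_1=Rz_2\}$ as well. Put $\kappa=n/\lambda$,
and fix $\eps$ as in Theorem~\ref{thm_Horseshoe}. For small $c>0$, let
$u\in E_\lambda$ be given by
\begin{equation}\label{eq_Field}
f=\eta f_0,\qquad g=\eta g_0+(z_1-Rz_2)^{\lambda-4}(z_2^2-c^2z_1^2),
\qquad\eta=c\eps/\lambda.
\end{equation}

{\em The contact structure.} As $c\to0$, $g$ tends to
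$(z_1-Rz_2)^{\lambda-4}z_2^2$, whose zeros on $S^3$ lie in $\{f_0>0\}$. So for
small $c$,
\begin{equation}\label{eq_Positive}
f>0\ \text{ on }\ K\cup\{z\in S^3:g(z)=0\}.
\end{equation}
In particular $u$ is nonsingular. Let $\omega$ be the closed form
(\ref{eq_Omega}). By (\ref{eq_Positive}) and homogeneity, the self-dual form
$\omega+s\omega_0$ has no zero on $\C^2$ for any $s>0$. It is therefore
symplectic and induces the standard orientation. Since $\omega$ restricts to
$d\alpha/\lambda$ on $S^3$, the form $\omega+s\omega_0$ is positive on
$\xi=u^\perp$ when $s$ is small. By Theorem~\ref{thm_Contact}(a), $\xi$ is
tight.

The plane fields orthogonal to $u+s(iz_1,iz_2)$, for $0\leq s\leq\infty$, join
$\xi$ to $\xi_0$ and are all transverse to $K$. The self-linking number is
constant along such a homotopy. So $K$ has self-linking number $-1$ in $\xi$,
and by Theorem~\ref{thm_Contact}(b) it is the standard transverse unknot.

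{\em The horseshoe.} Use coordinates $\theta=\arg z_1$ and $w=z_2/(cz_1)$ on
the solid torus $|w|\leq2$. By (\ref{eq_Frame}), the flow of $u$ is
\[
\dot w=\frac{\bar g}{cz_1^2},\qquad
\dot\theta=f-\im\frac{\bar g\bar z_2}{z_1}.
\]
On this solid torus $|z_1|=1+O(c^2)$, $f_0=1+O(c^2)$ and
$g_0=-in\bar z_1\bar z_2+O(c^3)$. Put $\tau=\lambda\theta$ and divide the field
by $c$. We obtain
\[
\dot w=e^{-i\tau}(\bar w^2-1)+i\eps\kappa w+O(c),\qquad\dot\tau=\eps+O(c^2),
\]
with the errors measured in $C^1$ and with $\tau\in\R/2\pi\lambda\Z$. This is a
small perturbation of the $\lambda$-fold cover of (\ref{eq_Model}). Hyperbolic
sets are structurally stable, and their periodic orbits move by an isotopy. So
for small $c$, by Lemma~\ref{lem_Realize}, every product
$\phi_1\cdots\phi_\lambda$ as in the statement is realized by closed flowlines
in the coordinates $(\theta,w)$. The Seifert framing of $K$ is given by the
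coordinate $e^{i\theta}w$, which is a positive multiple of $z_2$. In that
framing the braid is $\Delta^2\phi_1\cdots\phi_\lambda$.

{\em The transverse type.} These flowlines satisfy $|w|\leq2$ and
$|dw/d\theta|\leq S$, for one constant $S$ independent of $c$. By
(\ref{eq_Frame}), $\alpha=\eta\,(d\theta+O(c^2))$ in the coordinates
$(\theta,w)$. So for small $c$, every curve obeying these two bounds is
transverse. The contraction $w\mapsto sw$, $0<s\leq1$, preserves the bounds. It
is thus a transverse isotopy from the flowlines to a thin satellite of $K$,
which is the required transverse closure.

Condition (\ref{eq_Positive}), the hyperbolic set, and the transversality of
the curves just described all persist under small changes of $u$ in
$E_\lambda$. This gives the open set $U_\lambda$. \qed

\begin{thm}\label{thm_Round}
For each even $\lambda\geq4$, every field in $U_\lambda$ has closed flowlines
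of every knot and link type.
\end{thm}
\pf Apply Theorem~\ref{thm_Ghrist} and Lemma~\ref{lem_Folds}(a) to the mirror
image of the given link, and then take mirror images again. This presents the
link as the closure of $\Delta^2\phi_1\phi_2\phi_3$, with negative folds
$\phi_j$. Append $\lambda-3$ identity braids, regarded as folds with empty
right interval. The itineraries arise from distinct sequences by the
substitution $0\mapsto0100\ldots0$, $1\mapsto1010\ldots0$, so they are
distinct. Now apply Proposition~\ref{prop_Field}. \qed

\section{A round Beltrami field with all transverse knots}

Theorem~\ref{thm_Ghrist} gives no control of self-linking numbers. We keep
Ghrist's idea that a template can contain copies of more complicated ones, but
we carry it out using only transverse isotopies. The first lemma lets us
perform the factors of a braid side by side.

\begin{lemma}\label{lem_Coil}
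Let $\beta,\gamma_1,\ldots,\gamma_m$ be braids on $n$ strands such that
$\gamma_1\cdots\gamma_m=\beta\Delta^{-2(m-1)}$. Let $\chi$ be the positive
riffle on $mn$ strands that moves the last $n$ strands to the front. Then
$\widehat\beta$ is transversely isotopic to the closure of
$(\gamma_1\oplus\cdots\oplus\gamma_m)\chi$.
\end{lemma}
\pf The braid $\chi$ is the $n$-fold parallel of a positive braid with $m$
strands and $m-1$ crossings. The closure $J$ of that braid is an unknot with
self-linking number $-1$. The closure of
$(\gamma_1\oplus\cdots\oplus\gamma_m)\chi$ is the satellite of $J$ with pattern
$\gamma_1\cdots\gamma_m$ in the blackboard framing. That framing is $m-1$, so
in the Seifert framing the pattern is
$\gamma_1\cdots\gamma_m\Delta^{2(m-1)}=\beta$. By
Theorem~\ref{thm_Contact}(b), $J$ is transversely isotopic to a Hopf fibre.
\qed

\medskip
The next lemma shows that $q^2$ riffles side by side cost only $O(q)$ riffles
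in succession. The saving was suggested by the quadratic size of the separated
set systems of \cite{LZ98}.

\begin{lemma}\label{lem_Grid}
Divide $q^2n$ strands into $q^2$ consecutive blocks of size $n$. Let $D$ be the
positive permutation braid that reverses the order of the blocks and preserves
the order within each block. Then $D$ is a product of $2q-2$ positive riffles.
If $\rho_1,\ldots,\rho_{q^2}$ are positive riffles on $n$ strands, then
$(\rho_1\oplus\cdots\oplus\rho_{q^2})D$ is a product of $3q-2$ positive
riffles.
\end{lemma}
\pf Suppose that the permutation of a positive permutation braid increases on
each of $r$ consecutive intervals that cover the strands. Then the braid is a
product of $r-1$ positive riffles: merge the first interval with the second,
the result with the third, and so on. No pair of strands crosses twice in this
process.

The braid $(\rho_1\oplus\cdots\oplus\rho_{q^2})D$ is a positive permutation
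braid. Number the blocks lexicographically by pairs $(i,j)$ with
$1\leq i,j\leq q$. Give a strand of block $(i,j)$ the label $(i,l)$, where
$l=2j-1$ or $l=2j$ according as it lies in the left or the right interval of
that block's riffle. Define an intermediate order on the strands by sorting
first by increasing $l$, then by decreasing $i$, and then by initial position.

The permutation from the initial order to the intermediate one increases on
each of the $q$ intervals $i=\mathrm{const}$. The permutation from the
intermediate order to the final one increases on each of the $2q$ intervals
$l=\mathrm{const}$. A pair inverted by the first permutation has different
values of $i$, and the larger value now comes first. This is also its final
order, so no pair is inverted twice. Our braid is therefore the product of the
two corresponding permutation braids, and hence of $(q-1)+(2q-1)$ riffles. For
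$D$ itself, use the same argument with $l=j$. \qed

\begin{prop}\label{prop_Riffles}
Every transverse link in $(S^3,\xi_0)$ is transversely isotopic to the closure
of a braid $\Delta^{-2}\rho_1\cdots\rho_{103}$, in which each $\rho_j$ is a
positive or negative riffle.
\end{prop}
\pf The standard generators of the braid group and their inverses are riffles.
So by Theorem~\ref{thm_Contact}(c), the link is the transverse closure of some
$\beta=\Delta^{-2}\rho_1\cdots\rho_k$. Choose such a presentation with $k$
minimal, allowing any number of strands. Let $q=\lceil\sqrt k\,\rceil$, and add
identity riffles until there are $m=q^2$ of them.

Apply Lemma~\ref{lem_Coil} with $\gamma_j=\Delta^{-2}\rho_j$. The full twist on
all $mn$ strands is $D^2$ times a full twist on each block. Write
$\rho_1\oplus\cdots\oplus\rho_m=G_+G_-$, where $G_+$ keeps the positive riffles
and $G_-$ the negative ones, with the identity on the other blocks. The new
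braid is
\[
\Delta^{-2}D^2G_+G_-\,\chi=\Delta^{-2}\,D\,D\,(G_+D)\,(G_-'D^{-1})\,\chi,
\]
where $G_-'=D^{-1}G_-D$ is $G_-$ with its blocks in reverse order. By
Lemma~\ref{lem_Grid} and its mirror image, this is $\Delta^{-2}$ times
\[
2(2q-2)+2(3q-2)+1=10q-7
\]
riffles. Minimality gives $(q-1)^2<k\leq10q-7$. This forces $q\leq11$, and so
$k\leq103$. \qed

\begin{thm}\label{thm_Transverse}
For each even $\lambda\geq312$, every field $u\in U_\lambda$ has closed
flowlines of every transverse link type of $u^\perp$.
\end{thm}
\pf Let $L$ be a transverse link. For each component of $L$, add a transverse
knot that has linking number $1$ with that component and $0$ with the other
components of $L$. Present the enlarged link as in
Proposition~\ref{prop_Riffles}. Apply Lemma~\ref{lem_Coil} with $m=103$,
$\gamma_1=\cdots=\gamma_{102}=1$ and $\gamma_{103}=\prod_j\Delta^{-2}\rho_j$.
The resulting braid is
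\[
\Delta^2\cdot\prod_{j=1}^{103}\big(1\oplus\Delta^{-2}\rho_j\big)\cdot
\big(\Delta^{-2}\chi\big).
\]
If $\phi$ is a fold, then so is $1\oplus\phi$, with the new strands in the left
interval. So by the mirror image of Lemma~\ref{lem_Folds}(b), this braid is
$\Delta^2$ times $3\cdot104=312$ negative folds. Moreover, every strand reads
an even number of $1$'s in each circuit. Add identity folds until there are
$\lambda$ of them.

It remains to check the itineraries. The strands with a given itinerary form an
interval, since a strand between two of them stays between them forever. The
braid permutes these intervals and carries each one as a flat ribbon. The
number of reversals in each circuit is even, so the ribbons close up to
disjoint annuli. Two strands with the same itinerary therefore lie on distinct
parallel components in one annulus. Such components have equal linking numbers
with every third component, and the added knots exclude this for two components
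of $L$.

Now delete the added knots. What remains presents $L$ as $\Delta^2$ times
$\lambda$ negative folds with distinct itineraries, and
Proposition~\ref{prop_Field} applies. \qed

\medskip
The Main Theorem follows from Corollary~\ref{cor_Necessary},
Proposition~\ref{prop_Field}, and Theorems~\ref{thm_Round}
and~\ref{thm_Transverse}.

\section{An ABC field with all knots}

The ABC field \cite{Dom86} is
\[
u=(A\sin z+C\cos y,\ B\sin x+A\cos z,\ C\sin y+B\cos x),
\]
and it satisfies $\curl u=u$ on Euclidean $\R^3$. We take $A=1$, $B=1-\eps$ and
$C=\nu\eps$, with $1\leq\nu\leq2$. All estimates below are uniform in $\nu$.
After translating $x$ by $\pi/2$, the flow is
\begin{equation}\label{eq_ABC}
\dot x=\sin z+C\cos y,\qquad\dot z=B\sin x+C\sin y,\qquad
\dot y=H:=\cos z-B\cos x.
\end{equation}
We regard $y$ as the height.

The {\em vertices} are the points $v=(x_v,z_v)=(j\pi,k\pi)$ with
$j\equiv k\pmod2$, and we put $s_v=(-1)^j$. When $\eps=0$, the vertical line
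over each vertex consists of zeros with normal eigenvalues $\pm1$. At every
height there are straight horizontal orbits from $v$ to $v\pm(\pi,s_v\pi)$. We
call the corresponding directed segments of the $(x,z)$-plane {\em edges}. To
an edge $e$ from $v$ to $v'$ we attach the function
\[
M_e(y)=2s_v+\nu\big((z_{v'}-z_v)\cos y-(x_{v'}-x_v)\sin y\big).
\]
It has a simple zero $y_e$, because $\nu\pi\sqrt2>2$. A {\em rung} is the
horizontal lift of $e$ to a height in $y_e+2\pi\Z$.

Call a polygonal link {\em admissible} if each component alternates between
rungs, traversed in the direction of their edges, and vertical segments,
traversed upwards where $s_v=1$ and downwards where $s_v=-1$. We also require
that the vertical segments have length in $[2\pi,14\pi]$ and lie at distance at
least $1$ from one another.

\begin{lemma}\label{lem_Shadow}
There is an $\eps_0>0$ such that, for $0<\eps<\eps_0$, every admissible link is
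isotopic to a union of closed orbits of (\ref{eq_ABC}).
\end{lemma}
\pf Apply Fenichel's theorem on the 3-torus and lift the result to $\R^3$. This
gives coordinates $(a,b,y)$ on a column $N_v=\{|a|,|b|\leq\delta\}$ over each
vertex, in which
\[
\dot a=a(1+O(\varrho)),\qquad\dot b=-b(1+O(\varrho)),\qquad
H=ab\,h+\eps(s_v+O(\varrho)).
\]
Here $\varrho=|a|+|b|+\eps$, and $h$ is a $C^1$ function bounded away from
zero.

Suppose that an orbit enters $N_v$ through a face $|b|=\delta$ at height $p$,
with $|a|=e^{-\ell/\eps}$ and $1\leq\ell\leq50$. Along its passage
$\int(|a|+|b|)\,dt$ is bounded and $ab$ is exponentially small. So the passage
lasts $\ell/\eps+O(1)$. The orbit leaves through the face $a=\pm\delta$
selected by the sign of $a$, at height $p+s_v\ell+O(\eps)$, with $b$
exponentially small.

To follow it to the next column, we use the functions
\[
I_v=H-C\big((z-z_v)\cos y-(x-x_v)\sin y\big).
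\]
From (\ref{eq_ABC}) we get $\dot H=C(\dot z\cos y-\dot x\sin y)$. Hence
$\dot I_v=O(\eps|H|)$ within any bounded horizontal distance of $v$. On
$\{ab=0\}$ we have $H=O(\eps)$, and each point of this set flows, forwards or
backwards, to within $O(\eps)$ of the line over $v$ in time $O(\log(1/\eps))$.
Therefore
\begin{equation}\label{eq_Level}
I_v=s_v\eps+o(\eps)
\end{equation}
on $\{ab=0\}$, and also at points exponentially close to this set. Now suppose
that our orbit leaves $N_v$ at height $q$ along the edge $e$ from $v$ to $v'$.
It reaches $N_{v'}$ in bounded time, with $H=O(\eps)$ throughout. So $y$
changes by $O(\eps)$ and $I_v$ changes by $O(\eps^2)$. Comparing $I_v$ with
$I_{v'}$, we find on arrival that
\begin{equation}\label{eq_Arrive}
I_{v'}=s_{v'}\eps+\eps M_e(q)+o(\eps).
\end{equation}
Since $h\neq0$, the functions $y$ and $I_{v'}$ are coordinates near $a=0$ on
the entry face of $N_{v'}$.

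Take one component of the admissible link. Its $j$-th vertical segment, with
$j$ counted cyclically, lies over $v_j$ and runs from height $y_j$ to height
$y_{j+1}$. It is followed by a rung over an edge $e_j$. Fix a small $r>0$, and
consider variables with
\[
|p_j-y_j|\leq2r,\qquad|q_j-y_{j+1}|\leq r.
\]
Start an orbit on the face of $N_{v_j}$ through which the polygon enters, at
height $p_j$, with $|a|=e^{-|q_j-p_j|/\eps}$. Choose the sign of $a$ so that it
leaves along $e_j$. It then leaves at height $q_j+O(\eps)$. By
(\ref{eq_Level}) and (\ref{eq_Arrive}), it arrives at the starting point of the
next orbit exactly when two equations of the form
\[
p_{j+1}-q_j+o(1)=0,\qquad M_{e_j}(q_j)+o(1)=0
\]
hold. The error terms are continuous, and they tend to zero with $\eps$
uniformly over all admissible links. For small $\eps$, the first expression has
opposite signs on the faces $p_{j+1}=y_{j+1}\pm2r$, and the second has opposite
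signs on the faces $q_j=y_{j+1}\pm r$. By the Poincar\'e--Miranda theorem all
these equations have a common solution, which gives a closed orbit.

Outside the columns, the orbits so obtained are $C^1$-close to the rungs. The
portions of the columns around different vertical segments are disjoint boxes,
and each contains one arc of the polygon and one arc of an orbit. Both arcs are
unknotted: the first has three straight sides, and $a$ is monotone along the
second. Their endpoints are close. So the two links are isotopic. \qed

\begin{thm}\label{thm_ABC}
For all small $\eps>0$ and all $\nu\in[1,2]$, the ABC field on $\R^3$ with
$(A,B,C)=(1,1-\eps,\nu\eps)$ is nonsingular, is orthogonal to a tight contact
structure, and has closed flowlines of every knot and link type.
\end{thm}
\pf Since $B^2+C^2<1$, the first two components of $u$ never vanish together.
This remains true as $(B,C)$ is scaled to $(0,0)$. By Gray's theorem on the
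3-torus, $u^\perp$ is isotopic to $\ker(\sin z\,dx+\cos z\,dy)$, whose lift is
the standard tight structure on $\R^3$.

By Lemma~\ref{lem_Shadow}, it remains to make a given link admissible. Draw an
oriented diagram of it in the $(x,z)$-plane, using segments parallel to the
axes, with corners in $8\pi\Z^2$ and with the $z$-segments crossing over the
$x$-segments. Divide the diagram into steps of length $2\pi$. Replace each step
by the unique path of two edges with the same endpoints. This path passes
through the centre of an adjacent square of the lattice $2\pi\Z^2$. Consecutive
steps use different centres, since each vertex is entered along one diagonal
and left along the other. So the new curve is embedded, except next to the
crossings of the diagram.

Lift the two edges of each step to rungs, as follows. On an $x$-segment, use
heights in $[4\pi,6\pi)$ and $[0,2\pi)$, in this order. On a $z$-segment, use
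heights in $[12\pi,14\pi)$ and $[8\pi,10\pi)$, except that the last rung of the
segment is placed in $[0,2\pi)$. Join consecutive rungs by vertical segments.
These have the required directions and lengths. Near each crossing, the
$x$-strand lies at heights below $6\pi$ and the $z$-strand at heights of at
least $8\pi$. The resulting link is therefore admissible. Sliding each centre
horizontally to the midpoint of its step is an isotopy, and it ends at a link
with the given diagram. \qed

\medskip
The range of eigenvalues in the Main Theorem is exact for topological link
types in nonsingular eigenfields. We have not determined the exact range for
transverse types, nor for eigenfields with zeros. The lowest cases are the
following.

\medskip\noindent
{\bf Question:} {\em Does some tight nonsingular field in $E_4$ realize every
transverse link type? Does some field in $E_3$, necessarily with zeros, contain
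all knots?}

\small
\begin{thebibliography}{MXYZ16}

\bibitem[Ben83]{Ben83} D.~Bennequin. Entrelacements et \'equations de Pfaff.
{\em Ast\'erisque} 107--108 (1983), 87--161.

\bibitem[BW83a]{BW83a} J.~Birman and R.~Williams. Knotted periodic orbits in
dynamical systems I: Lorenz's equations. {\em Topology} 22 (1983), 47--82.

\bibitem[BW83b]{BW83b} J.~Birman and R.~Williams. Knotted periodic orbits in
dynamical systems II: knot holders for fibered knots. {\em Contemp. Math.} 20
(1983), 1--60.

\bibitem[Dom86]{Dom86} T.~Dombre, U.~Frisch, J.~Greene, M.~H\'enon, A.~Mehr and
A.~Soward. Chaotic streamlines in the ABC flows. {\em J. Fluid Mech.} 167
(1986), 353--391.

\bibitem[EG00]{EG00} J.~Etnyre and R.~Ghrist. Contact topology and
hydrodynamics III: knotted flowlines. arXiv:math-ph/9906021; published version
in {\em Trans. Amer. Math. Soc.} 352 (2000).

\bibitem[Eli90]{Eli90} Y.~Eliashberg. Filling by holomorphic discs and its
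applications. In {\em Geometry of Low-Dimensional Manifolds 2}, London Math.
Soc. Lecture Notes 151, 1990.

\bibitem[Eli92]{Eli92} Y.~Eliashberg. Contact 3-manifolds twenty years since
J.~Martinet's work. {\em Ann. Inst. Fourier} 42 (1992), 165--192.

\bibitem[Eli93]{Eli93} Y.~Eliashberg. Legendrian and transversal knots in tight
contact 3-manifolds. In {\em Topological Methods in Modern Mathematics},
Publish or Perish, 1993.

\bibitem[EP12]{EP12} A.~Enciso and D.~Peralta-Salas. Knots and links in steady
solutions of the Euler equation. {\em Ann. of Math.} 175 (2012), 345--367.

\bibitem[EPR23]{EPR23} A.~Enciso, D.~Peralta-Salas and \'A.~Romaniega. Beltrami
fields exhibit knots and chaos almost surely. {\em Forum Math. Sigma} 11
(2023).

\bibitem[EPT17]{EPT17} A.~Enciso, D.~Peralta-Salas and F.~Torres de Lizaur.
Knotted structures in high-energy Beltrami fields on the torus and the sphere.
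{\em Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017); arXiv:1505.01605.

\bibitem[Fen79]{Fen79} N.~Fenichel. Geometric singular perturbation theory for
ordinary differential equations. {\em J. Differential Equations} 31 (1979),
53--98.

\bibitem[Ghr97]{Ghr97} R.~Ghrist. Branched two-manifolds supporting all links.
{\em Topology} 36 (1997), 423--448.

\bibitem[GHS97]{GHS97} R.~Ghrist, P.~Holmes and M.~Sullivan. {\em Knots and
Links in Three-Dimensional Flows}. Lecture Notes in Math. 1654, Springer, 1997.

\bibitem[Gro85]{Gro85} M.~Gromov. Pseudo holomorphic curves in symplectic
manifolds. {\em Invent. Math.} 82 (1985), 307--347.

\bibitem[HSS25]{HSS25} U.~Hryniewicz, P.~Salom\~ao and R.~Siefring. On the knot
types of periodic Reeb orbits of dynamically convex contact forms.
arXiv:2512.08190.

\bibitem[Kin00]{Kin00} E.~Kin. The third power of the Smale horseshoe induces
all link types. {\em J. Knot Theory Ramifications} 9 (2000).

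\bibitem[LZ98]{LZ98} B.~Leclerc and A.~Zelevinsky. Quasicommuting families of
quantum Pl\"ucker coordinates. {\em Amer. Math. Soc. Transl. Ser. 2} 181
(1998).

\bibitem[Mos73]{Mos73} J.~Moser. {\em Stable and Random Motions in Dynamical
Systems}. Princeton University Press, 1973.

\bibitem[MXYZ16]{MXYZ16} T.~McMillen, J.~Xin, Y.~Yu and A.~Zlato\v s. Ballistic
orbits and front speed enhancement for ABC flows. arXiv:1606.01461.

\bibitem[PS20]{PS20} D.~Peralta-Salas and R.~Slobodeanu. Contact structures and
Beltrami fields on the torus and the sphere. arXiv:2004.10185.

\bibitem[Shi67]{Shi67} L.~P.~Shilnikov. On a Poincar\'e--Birkhoff problem.
{\em Math. USSR-Sb.} 3 (1967), 353--371.

\bibitem[Wil14]{Wil14} P.~Wilczy\'nski. Complicated dynamics in planar
polynomial equations. arXiv:1410.4770.

\end{thebibliography}

\end{document}
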